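\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cball}{\overline{B}}

\begin{document}

\title{Recognizing cubes from the convexity of metric balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bing asked whether a compact $n$-dimensional metric space with unique and non-branching geodesics is an $n$-cell. This is classical for $n\le 3$. This work gives an affirmative answer in every dimension for spaces with convex metric balls, and it suffices that the balls are convex within one convex set with nonempty interior. No curvature bound is assumed. In infinite dimension, strictly convex balls are shown to force the Hilbert cube, which extends Keller's theorem from convex subsets of Hilbert space to metric spaces. Together, the two results characterize the cubes $[0,1]^n$, $0\le n\le\infty$, in metric terms. The proofs use Pareto sets of finitely many distance functions, which provide both coordinates and finite-dimensional approximations. As an application, the small spheres of a Busemann G-space with convex balls are shown to be topological spheres that bound cells.
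\end{abstract}

\section{Introduction}

In a convex subset of Euclidean space, any two points are joined by exactly one geodesic, and two geodesics cannot share an initial segment and then separate. It is an old question how much topology these two properties determine in a general metric space. For compact spaces, Bing asked whether they force the space to be a cell; see~\cite{rolfsen68}. For spaces in which they hold locally and geodesics can be prolonged, Busemann conjectured that they force the space to be a manifold~\cite{busemann}. A major difficulty in both questions is that the axioms give no quantitative control on the distance function.

We study these questions for spaces with \emph{convex metric balls}. This assumption is again purely qualitative. It holds locally under an upper curvature bound and under Busemann's nonpositive curvature condition. It also holds in every Hilbert geometry, although the only nonpositively curved one is hyperbolic space~\cite{kellyStraus}.

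\paragraph{Related work.} Three lines of research are relevant here.

(i) Bing's question was answered affirmatively by Lelek and Nitka~\cite{lelekNitka} in dimension at most two, and by Rolfsen~\cite{rolfsen68,rolfsen70} in dimension three. In higher dimensions, Rolfsen obtained results for spaces that are already known to be manifolds. Under much stronger metric assumptions, namely an upper sectional and a lower Ricci curvature bound, Kapovitch, Kell and Ketterer~\cite{kkk} proved that the space is a manifold with boundary.

(ii) Busemann's G-spaces are manifolds in dimension at most four~\cite{busemann,krakus,thurston}; see~\cite{halversonRepovs} for a survey. In higher dimensions, the results that we know of impose comparison conditions on the distance function. These include an upper curvature bound~\cite{berestovskii03}, nonpositive curvature in the sense of Busemann~\cite{andreev,fujiokaGu25}, and the Finsler-type conditions of Fujioka and Gu~\cite{fujiokaGu26}. If small balls are merely convex, then the space is finite-dimensional by a theorem of Berestovskii~\cite{berestovskii77}, and its small spheres are topologically homogeneous by work of Berestovskii, Halverson and Repov\v{s}~\cite{bhr}. The topology of these spaces is the subject of~\cite[Problems 7.5 and 7.6]{fujiokaGu26}.

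(iii) Keller~\cite{keller} proved that every infinite-dimensional compact convex subset of Hilbert space is homeomorphic to the Hilbert cube. Toru\'nczyk~\cite{torunczyk} characterized the Hilbert cube by general position properties, and Daverman and Walsh~\cite{davermanWalsh} gave a homological version of this characterization. We are not aware of a version of Keller's theorem for metric spaces without a linear structure.

\paragraph{Contribution.} We answer Bing's question for spaces with convex balls in all finite dimensions (Theorem~\ref{theo:finite}), and we prove its infinite-dimensional analogue for strictly convex balls (Theorem~\ref{theo:infinite}). It follows that a compact metrizable space is a cube if and only if it carries a geodesic metric with strictly convex balls and no branching. We also determine the topology of the small balls and spheres in a G-space with convex balls. We do not answer Bing's question in the absence of any convexity of balls.

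Our main tool is the set of Pareto optimal points of finitely many distance functions. It takes the place of the barycentric simplices that Kleiner~\cite{kleiner} introduced for spaces with an upper curvature bound, and our dimension count follows his. Pareto sets require only the convexity of balls. They also carry coordinates consisting of distance functions, which is what allows us to recognize metric spheres as manifolds.

\paragraph{Outline.} Section~\ref{s:contractions} collects the consequences of non-branching, and Section~\ref{s:pareto} those of strictly convex balls. The two are combined in Section~\ref{s:finite} for finite-dimensional spaces and in Section~\ref{s:infinite} for infinite-dimensional spaces. Applications are given in Section~\ref{s:applications}.

\paragraph{Mathematical setting.} In a metric space $(X,d)$ we write $d_p:=d(p,\cdot)$, and $\cball(p,r)$ and $S(p,r)$ denote closed balls and spheres. A geodesic is an isometric copy of a compact interval. Suppose that any two points $x,y$ are joined by a unique geodesic $[x,y]$, and let $[x,y):=[x,y]\setminus\{y\}$. For $t\in[0,1]$, the \emph{contraction} $h_{p,t}:X\to X$ sends $x$ to the point of $[p,x]$ at distance $t\,d(p,x)$ from $p$.

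Following the classical terminology, a nonempty compact metric space is \emph{strongly convex without ramifications}, or an \emph{SCWR space}, if any two points are joined by a unique geodesic and $h_{p,t}$ is injective for all $p$ and all $t>0$. A subset is \emph{convex} if it contains $[x,y]$ together with $x$ and $y$. A nonempty closed convex subset of an SCWR space is again an SCWR space. We say that the space has \emph{convex balls} if
\begin{equation}\label{eq:convexBalls}
d_p(m)\le\max\{d_p(x),d_p(y)\}\qquad\text{for all } p,x,y \text{ and all } m\in[x,y].
\end{equation}
It has \emph{strictly convex balls} if the inequality is strict whenever $m\notin\{x,y\}$. For a convex subset, these terms refer to the subset as a metric space in its own right.

We write $I^n:=[0,1]^n$, so that $I^\infty$ is the Hilbert cube. An $n$-cell is a space homeomorphic to $I^n$. Dimension means covering dimension, for which we refer to~\cite{hurewiczWallman}. Homology is singular with integer coefficients, and $|z|$ is the support of a chain $z$. Bing's question reads as follows.

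\begin{problem}\label{problem:bing}
Is every SCWR space of dimension $n$ homeomorphic to $I^n$?
\end{problem}

\section{Geodesic contractions}\label{s:contractions}

Throughout this section, $X$ is an SCWR space with more than one point. The arguments are in the spirit of~\cite{lelekNitka,rolfsen70,thurston}.

By compactness and uniqueness of geodesics, $h_{p,t}(x)$ is continuous in $(p,t,x)$. Moreover,
\begin{equation}\label{eq:contraction}
h_{p,s}\circ h_{p,t}=h_{p,st},\qquad d(x,h_{p,t}(x))\le(1-t)\diam X .
\end{equation}
For small $t>0$, the map $h_{p,t}$ embeds $X$ into any given neighborhood of $p$. Hence every subset with nonempty interior has the same dimension as $X$. Injectivity of the contractions also gives
\begin{equation}\label{eq:nonBranching}
[p,x]\cap[p,y]\neq\{p\}\ \text{ and }\ d_p(x)\le d_p(y)\quad\Longrightarrow\quad x\in[p,y].
\end{equation}
Indeed, let $y'\in[p,y]$ satisfy $d_p(y')=d_p(x)$. A common point other than $p$ equals both $h_{p,t}(x)$ and $h_{p,t}(y')$ for some $t>0$, so that $x=y'$.

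\subsection{Essential points}

\begin{definition}
A point $e\in X$ is \emph{essential} if $H_j(X,X\setminus\{e\})\neq0$ for some $j$.
\end{definition}

\begin{proposition}\label{prop:essential}
Let $z$ be a chain with $e\notin|\partial z|$ whose class in $H_j(X,X\setminus\{e\})$ is nonzero. Then:
\begin{enumerate}[label=(\roman*)]
\item for every $q\neq e$ there is $p\in|\partial z|$ with $e\in[q,p)$;
\item every point sufficiently close to $e$ is essential and belongs to $|z|$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Suppose that there is no such $p$. Then the homotopy $h_{q,t}$, $t\in[0,1]$, keeps $|\partial z|$ away from $e$. Hence $z$ is homologous in $(X,X\setminus\{e\})$ to a chain supported in $\{q\}$, and its class vanishes.

(ii) Let $r:=d(e,|\partial z|)$ and $0<d(q,e)<r^2/\diam X$. In particular, $q\notin|\partial z|$. Take $p$ as in (i) and set $t:=d(p,e)/d(p,q)$, so that $h_{p,t}(q)=e$. Since $1-t\le d(q,e)/r$, the maps $h_{p,s}$ with $s\in[t,1]$ move every point by less than $r$. They keep $|\partial z|$ away from $e$, and therefore $(h_{p,t})_*z$ and $z$ have the same class in $H_j(X,X\setminus\{e\})$.

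Being injective, $h_{p,t}$ is a map of pairs $(X,X\setminus\{q\})\to(X,X\setminus\{e\})$. Thus the class of $z$ in $H_j(X,X\setminus\{q\})$ is nonzero. It follows that $q$ is essential and $q\in|z|$.
\end{proof}

In particular, geodesics can be prolonged through essential points. The next statement is a classical consequence of prolongation; compare~\cite[\S 20]{busemann}.

\begin{corollary}\label{cor:strict}
If $X$ has convex balls and $p$ is essential, then~\eqref{eq:convexBalls} is strict for this $p$ whenever $m\notin\{x,y\}$.
\end{corollary}
\begin{proof}
Suppose that $d_p(m)\ge\max\{d_p(x),d_p(y)\}$ with $m\in[x,y]\setminus\{x,y\}$. Then $m\ne p$, and there is $p'$ with $p\in[m,p')$. Apply~\eqref{eq:convexBalls} to $p'$. After exchanging $x$ and $y$ if necessary, we get
\[
d(p',m)\le d(p',x)\le d(p',p)+d(p,x)\le d(p',p)+d(p,m)=d(p',m).
\]
Equality holds throughout. Hence $p$ lies on both $[p',x]$ and $[p',m]$, and these geodesics have the same length. By~\eqref{eq:nonBranching} we obtain $x=m$, a contradiction.
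\end{proof}

To find essential points, or to exploit their absence, we use two known results. The first is due to Dugundji~\cite{dugundji}. A metrizable space is an absolute retract if any two points are joined by a path that depends continuously on them and is constant when they coincide, and if every point has arbitrarily small neighborhoods that contain the paths between their points. Thus \emph{an SCWR space with convex balls is an absolute retract}. The second result is the following.

\begin{theorem}[{\cite[\S 2]{davermanWalsh}}]\label{theo:codimension}
Let $Z$ be a compact absolute neighborhood retract such that $H_*(Z,Z\setminus\{x\})=0$ for all $x\in Z$. Then $H_*(U,U\setminus A)=0$ for every open set $U$ and every closed finite-dimensional set $A$.
\end{theorem}

\subsection{Cone structure in the presence of a cell}

For $\dim X=n<\infty$, let $X^\circ$ be the set of points that are interior points of some $n$-cell in $X$, the interior being that of the cell as a manifold. Let $\partial X:=X\setminus X^\circ$.

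\begin{lemma}\label{lem:cellsAreOpen}
Let $\dim X=n<\infty$ and $X^\circ\neq\emptyset$. Then:
\begin{enumerate}[label=(\roman*)]
\item the interior of every $n$-cell in $X$ is open in $X$;
\item $[p,q)\subset X^\circ$ for all $p\in X^\circ$ and $q\in X$;
\item $X^\circ$ is the set of essential points.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $e$ be an interior point of an $n$-cell $E$, and let the chain $z$ represent a generator of $H_n(E,\partial E)$. We claim that its class in $H_n(X,X\setminus\{e\})$ is nonzero. Otherwise $z=\partial w+z'$ with $e\notin|z'|$. Choose an open coordinate ball $V$ about $e$ in $E$ whose closure misses $|z'|\cup\partial E$. Collapsing the complement of $V$ to a point $*$ defines a continuous map $\theta:E\cup|z'|\to\Sbb^n$. Since $\dim X\le n$, this map extends to $X$. Now $\theta_*z$ represents a generator of $H_n(\Sbb^n,*)$. On the other hand, $\theta_*z=\partial\theta_*w+\theta_*z'$ and $\theta_*z'$ is supported in $\{*\}$, a contradiction.

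Hence $e$ is essential, and $E$ is a neighborhood of $e$ by Proposition~\ref{prop:essential}~(ii).

(ii) If $p$ is an interior point of $E$ and $t>0$, then $h_{q,t}(p)$ is an interior point of the $n$-cell $h_{q,t}(E)$.

(iii) We have seen that the points of $X^\circ$ are essential. Conversely, let $e$ be essential and choose $p\in X^\circ\setminus\{e\}$. By Proposition~\ref{prop:essential}~(i), $e\in[p,q)$ for some $q$. Hence $e\in X^\circ$ by (ii).
\end{proof}

\begin{proposition}\label{prop:cone}
Let $\dim X=n<\infty$ and $o\in X^\circ$. Then:
\begin{enumerate}[label=(\roman*)]
\item the map $(u,t)\mapsto h_{o,t}(u)$ induces a homeomorphism from the cone over $\partial X$ onto $X$;
\item $\partial X$ is homotopy equivalent to $\Sbb^{n-1}$;
\item if $n\ge2$, the homeomorphisms of $\partial X$ act transitively on $\partial X$.
\end{enumerate}
\end{proposition}
\begin{proof}
The set $\partial X$ is compact by Lemma~\ref{lem:cellsAreOpen}~(i). We first note that every geodesic $[a,b]$ with $a\ne b$ is contained in a geodesic $[a,v]$ with $v\in\partial X$. Indeed, let $v$ be a point of the compact set $\{y: b\in[a,y]\}$ that is farthest from $a$. By Proposition~\ref{prop:essential}~(i), $v$ is not essential.

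(i) The map is surjective by the preceding remark. Suppose that $h_{o,s}(u)=h_{o,t}(v)$ with $u,v\in\partial X$ and $0<s\le t$. Then $v=h_{o,s/t}(u)$ by~\eqref{eq:contraction} and injectivity. If $s<t$, this point lies in $[o,u)\subset X^\circ$, which is impossible. Hence $s=t$ and $u=v$. Also $h_{o,t}(u)=o$ only for $t=0$. The induced map is therefore a continuous bijection between compact spaces.

(ii) The cones $h_{o,t}(X)$, $t>0$, form a neighborhood basis at $o$, and so do the concentric balls of a chart. In each family, the inclusions become homotopy equivalences when $o$ is removed. Choosing four nested neighborhoods alternately from the two families shows that a punctured cone and a punctured ball are homotopy equivalent.

(iii) For $m\in X^\circ$ and $u\in\partial X$, there is $v\in\partial X$ with $m\in[u,v]$. This point is unique. Indeed, for two such points $v\neq v'$, \eqref{eq:nonBranching} would give $v\in[m,v')\subset X^\circ$, up to exchanging them. The map $a_m:u\mapsto v$ is an involution of $\partial X$ with closed graph, hence a homeomorphism.

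Given $u\in\partial X$, let $v:=a_o(u)$. The midpoint of $[u,v]$ lies in $[o,u)\cup[o,v)\subset X^\circ$. Therefore the midpoint $m'$ of $[u',v]$ lies in $X^\circ$ for every $u'\in\partial X$ close to $u$, and $a_{m'}(u')=v$. This shows that the orbits of the homeomorphism group of $\partial X$ are open. Since $\partial X$ is connected by (ii), there is only one orbit.
\end{proof}

\section{Pareto sets}\label{s:pareto}

In this section, $Y$ is an SCWR space with strictly convex balls. Non-branching is not used.

\begin{definition}
The \emph{Pareto set} $P(S)$ of a nonempty finite set $S\subset Y$ consists of all $x\in Y$ for which no $y\in Y$ satisfies $d_p(y)<d_p(x)$ for all $p\in S$.
\end{definition}

The set $P(S)$ is compact, and $P(T)\subset P(S)$ for $T\subset S$. Furthermore,
\begin{equation}\label{eq:paretoRigid}
x\in P(S)\ \text{ and }\ d_p(y)\le d_p(x)\ \text{ for all } p\in S\quad\Longrightarrow\quad y=x .
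\end{equation}
Otherwise the midpoint of $[x,y]$ would be strictly closer than $x$ to every point of $S$.

\subsection{Distance coordinates}

\begin{proposition}\label{prop:coordinates}
Let $S=\{p_0,\dots,p_k\}$ with $k\ge1$, and let $\Phi:=(d_{p_0},\dots,d_{p_{k-1}}):Y\to\Rbb^k$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\Phi$ embeds $P(S)$ into $\Rbb^k$, so that $\dim P(S)\le k$;
\item if $x\in P(S)$ lies in no $P(T)$ with $T\subsetneq S$, then $\Phi(P(S))$ is a neighborhood of $\Phi(x)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $x,y\in P(S)$ satisfy $\Phi(x)=\Phi(y)$. We may assume that $d_{p_k}(y)\le d_{p_k}(x)$, and then $x=y$ by~\eqref{eq:paretoRigid}.

(ii) Inequalities between vectors are meant componentwise. Since $x\notin P(S\setminus\{p_k\})$, there is $x'$ with $\Phi(x')<\Phi(x)$. By strict convexity, every $y\in[x',x)$ satisfies $\Phi(y)<\Phi(x)$. In particular, the compact set $Y_c:=\{y:\Phi(y)\le c\}$ is nonempty for $c$ close to $\Phi(x)$. Let $y_c$ minimize $d_{p_k}$ on $Y_c$. A point strictly closer than $y_c$ to all of $S$ would lie in $Y_c$ and contradict minimality. Hence $y_c\in P(S)$.

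Every fixed $y\in[x',x)$ belongs to $Y_c$ once $c$ is close enough to $\Phi(x)$. Letting $y$ tend to $x$, we obtain
\[
\limsup_{c\to\Phi(x)}d_{p_k}(y_c)\le d_{p_k}(x).
\]
By~\eqref{eq:paretoRigid}, every limit point of $y_c$ as $c\to\Phi(x)$ equals $x$. Since Pareto sets are closed, $y_c$ lies in no $P(T)$ with $T\subsetneq S$ when $c$ is close to $\Phi(x)$.

For such $c$ we claim that $\Phi(y_c)=c$, which completes the proof. Suppose that $d_{p_i}(y_c)<c_i$ for some $i<k$. There is a point $y'$ strictly closer than $y_c$ to every point of $S\setminus\{p_i\}$, and every point of $[y',y_c)$ has the same property. Those close to $y_c$ also satisfy $d_{p_i}<c_i$. They lie in $Y_c$ and have a smaller value of $d_{p_k}$ than $y_c$, a contradiction.
\end{proof}

\subsection{Finite-dimensional approximations}

The next result provides small maps into finite-dimensional sets. Its second part keeps the image on a prescribed sphere, which is needed in Section~\ref{s:infinite}.

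\begin{proposition}\label{prop:approximation}
Let $S$ be a finite subset of $Y$ such that every point of $Y$ is within distance $\eta$ of $S$.
\begin{enumerate}[label=(\roman*)]
\item There is a continuous map $\rho:Y\to P(S)$ with $d(x,\rho(x))\le2\eta$ for all $x$.
\item For $o\in Y$ and $R>0$, there is a continuous map $\rho_R:S(o,R+3\eta)\to S(o,R)\cap P(S\cup\{o\})$ with $d(x,\rho_R(x))\le5\eta$ for all $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $x\in Y$ let
\[
\varphi_x(y):=\max_{p\in S}\big(d_p(y)-d_p(x)\big).
\]
By strict convexity of balls, $\varphi_x(m)<\max\{\varphi_x(y),\varphi_x(y')\}$ for $m\in[y,y']\setminus\{y,y'\}$. Hence $\varphi_x$ has a unique minimizer $\rho_C(x)$ on each nonempty closed convex set $C$. By uniqueness and compactness, $\rho_C$ is continuous. Since $\varphi_x\le d_x$, the minimum is at most $d(x,C)$. Choosing $p\in S$ with $d_p(x)\le\eta$, we obtain
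\begin{equation}\label{eq:displacement}
d(x,\rho_C(x))\le d_p(x)+d_p(\rho_C(x))\le2\eta+d(x,C).
\end{equation}

(i) Take $\rho:=\rho_Y$. By minimality, its values lie in $P(S)$.

(ii) Take $C:=\cball(o,R)$ and $x\in S(o,R+3\eta)$. Then $d(x,C)=3\eta$, so~\eqref{eq:displacement} gives the required bound. A point strictly closer than $\rho_C(x)$ to all of $S\cup\{o\}$ would lie in $C$ and have a smaller value of $\varphi_x$. Hence $\rho_C(x)\in P(S\cup\{o\})$.

By (i) we have $\rho(x)\notin C$, so $\rho(x)\neq\rho_C(x)$. On $[\rho(x),\rho_C(x))$ the function $\varphi_x$ is smaller than $\varphi_x(\rho_C(x))$, so this set does not meet $C$. Therefore $d_o(\rho_C(x))=R$, and we can take $\rho_R:=\rho_C$.
\end{proof}

\begin{corollary}\label{cor:chart}
If $1\le\dim Y=n<\infty$, there are points $p_0,\dots,p_{n-1}\in Y$ and an $n$-cell $E\subset Y$ that $(d_{p_0},\dots,d_{p_{n-1}})$ maps homeomorphically onto a closed cube in $\Rbb^n$.
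\end{corollary}
\begin{proof}
Call a finite set $T$ \emph{nondegenerate} if $P(T)$ contains a point that lies in no $P(T')$ with $T'\subsetneq T$. Each $P(S)$ is the union of the sets $P(T)$ over the nondegenerate subsets $T$ of $S$. By Proposition~\ref{prop:coordinates}, $P(T)$ contains a cell of dimension $\#T-1$ if $T$ is nondegenerate. Hence $\#T\le n+1$, and it suffices to find a nondegenerate set with exactly $n+1$ points.

If there were none, the sum theorem would give $\dim P(S)\le n-1$ for all $S$. By Proposition~\ref{prop:approximation}~(i), $Y$ would admit maps with arbitrarily small fibers into compact spaces of dimension at most $n-1$. This implies $\dim Y\le n-1$, a contradiction.
\end{proof}

\section{Analysis of finite-dimensional spaces}\label{s:finite}

We can now answer Problem~\ref{problem:bing} for spaces with convex balls.

\begin{theorem}\label{theo:finite}
Let $X$ be an SCWR space of dimension $n<\infty$. Assume that some $n$-dimensional closed convex subset $Y\subset X$ has convex balls. Then $X$ is homeomorphic to $I^n$. If $n\ge1$, the set $\partial X$ is homeomorphic to $\Sbb^{n-1}$.
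\end{theorem}

The dimension condition on $Y$ holds whenever $Y$ has nonempty interior, and in particular for $Y=X$. In view of Proposition~\ref{prop:cone}, the main task is to show that $\partial X$ is a manifold. This rests on the following lemma.

\begin{lemma}\label{lem:sphereChart}
Under the assumptions of Theorem~\ref{theo:finite} with $n\ge1$, there are a point $o\in X^\circ$ and a chart $V\to\Rbb^n$, defined on a nonempty open set $V\subset X^\circ$, whose first coordinate is $d_o$.
\end{lemma}
\begin{proof}
The space $Y$ is an absolute retract. If it had no essential point, Theorem~\ref{theo:codimension} with $U=A=Y$ would give $H_0(Y)=0$. So $Y$ has an essential point. By Proposition~\ref{prop:essential}~(ii), a small closed ball $Y'$ of $Y$ about this point consists of essential points of $Y$. The ball $Y'$ is convex and has dimension $n$. By Corollary~\ref{cor:strict}, it has strictly convex balls.

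Corollary~\ref{cor:chart} applied to $Y'$ provides an $n$-cell $E$ with distance coordinates. The first of them is $d_o$ for some $o\in Y'$. Since $Y^\circ\ne\emptyset$ and $o$ is essential in $Y$, Lemma~\ref{lem:cellsAreOpen}~(iii) applied to $Y$ gives $o\in Y^\circ\subset X^\circ$. The interior $V$ of $E$ is open in $X$ by Lemma~\ref{lem:cellsAreOpen}~(i).
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{theo:finite})]
For $n=0$, the connected space $X$ is a point. Let $n\ge1$ and take $o$ and $V$ from Lemma~\ref{lem:sphereChart}. By Proposition~\ref{prop:cone}, $X$ is the cone over $\partial X$ with vertex $o$, and $\partial X$ is homotopy equivalent to $\Sbb^{n-1}$. It remains to show that $\partial X$ is homeomorphic to $\Sbb^{n-1}$.

If $n=1$, then $\partial X$ contains no arc, because $X$ contains no $2$-cell. Its two path components are therefore points.

Let $n\ge2$. Choose $x\in V\setminus\{o\}$ and set $R:=d_o(x)$. Since $d_o$ is a coordinate on $V$, the set $V\cap S(o,R)$ is an $(n-1)$-manifold, and it is open in $X^\circ\cap S(o,R)$. By Proposition~\ref{prop:cone}~(i), the map
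\[
u\mapsto h_{o,R/d_o(u)}(u)
\]
is a homeomorphism from the open subset $\{u\in\partial X:d_o(u)>R\}$ of $\partial X$ onto $X^\circ\cap S(o,R)$. Hence some point of $\partial X$ has a neighborhood homeomorphic to $\Rbb^{n-1}$. By Proposition~\ref{prop:cone}~(iii), every point does.

Thus $\partial X$ is a closed topological manifold that is homotopy equivalent to $\Sbb^{n-1}$. It is homeomorphic to $\Sbb^{n-1}$ by the classification of curves and surfaces and by the topological Poincar\'e conjecture, which holds in all dimensions~\cite{newman,freedman,morganTian}.
\end{proof}

\section{Analysis of infinite-dimensional spaces}\label{s:infinite}

The following result extends Keller's theorem to metric spaces.

\begin{theorem}\label{theo:infinite}
Every infinite-dimensional SCWR space with strictly convex balls is homeomorphic to the Hilbert cube.
\end{theorem}

The proof relies on the criterion of Daverman and Walsh~\cite{davermanWalsh}. It states that a compact absolute neighborhood retract is a Hilbert cube manifold provided that it has the following two properties.
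\begin{enumerate}[label=(\alph*)]
\item \emph{Disjoint \v{C}ech carriers}: for open pairs $(U_1,V_1)$ and $(U_2,V_2)$, any classes in $H_*(U_1,V_1)$ and $H_*(U_2,V_2)$ come from the \v{C}ech homology of disjoint compact pairs. This holds in particular if the classes are represented by singular chains with disjoint supports.
\item \emph{Disjoint disks}: any two maps from $I^2$ to the space can be approximated uniformly by maps with disjoint images.
\end{enumerate}
For the rest of this section, $X$ satisfies the assumptions of Theorem~\ref{theo:infinite}.

\subsection{Homological general position}

\begin{lemma}\label{lem:negligible}
Let $A\subset X$ be closed and finite-dimensional. Then $H_*(U,U\setminus A)=0$ for every open set $U$. Moreover, every map from a finite graph to $X$ can be approximated by maps that miss $A$.
\end{lemma}
\begin{proof}
By Theorem~\ref{theo:codimension}, the first claim follows if $X$ has no essential point. Suppose that a chain $z$ has a nonzero class in $H_j(X,X\setminus\{e\})$. Take $\rho$ from Proposition~\ref{prop:approximation}~(i) with $2\eta<d(e,|\partial z|)$. The geodesic homotopy from the identity to $\rho$ keeps $|\partial z|$ away from $e$, so $\rho_*z$ has the same class as $z$. By Proposition~\ref{prop:essential}~(ii), the finite-dimensional set $|\rho_*z|\subset P(S)$ is a neighborhood of $e$. This contradicts $\dim X=\infty$.

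Now let $U$ be an open ball. Since $U$ is path connected and $H_0(U,U\setminus A)=H_1(U,U\setminus A)=0$, the set $U\setminus A$ is nonempty and path connected. The second claim follows by subdividing the graph finely, moving the vertices off $A$, and joining adjacent vertices in small balls with $A$ removed.
\end{proof}

\begin{corollary}\label{cor:carriers}
The space $X$ has property (a).
\end{corollary}
\begin{proof}
Represent the first class by a chain $z_1$. For small $\eta$, the geodesic homotopy to $\rho$ keeps $|z_1|$ in $U_1$ and $|\partial z_1|$ in $V_1$. Hence the class is also represented by $\rho_*z_1$, whose support $A$ is compact and finite-dimensional. By Lemma~\ref{lem:negligible} and the five lemma, the inclusion $(U_2\setminus A,V_2\setminus A)\to(U_2,V_2)$ induces an isomorphism in homology. So the second class is represented by a chain that misses $A$.
\end{proof}

\subsection{Disjoint disks}

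Homology alone cannot separate two disks. We use the distance to a point $o$ as a height function and deform each disk into horizontal plates joined by vertical walls. This adapts a device of Daverman~\cite{daverman} for products with a line. In our setting, points can only be moved towards $o$, and the horizontal plates are supplied by Proposition~\ref{prop:approximation}~(ii).

Fix $o\in X$ and $r>0$, and let $X':=\{x:d_o(x)\ge r\}$. For $0<R\le d_o(x)$, let $x^R$ denote the point of $[o,x]$ at distance $R$ from $o$. Define the radial projection $\pi:X'\to S(o,r)$ by $\pi(x):=x^r$. For compact $A\subset X'$, the \emph{shadow} of $A$ is the compact set $\widehat A:=\pi^{-1}(\pi(A))$.

\begin{lemma}\label{lem:shadow}
The shadow $\widehat A$ is finite-dimensional if $A\subset X'$ is a geodesic, or if $A$ is a compact finite-dimensional subset of a sphere $S(o,R)$ with $R\ge r$.
\end{lemma}
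\begin{proof}
By~\eqref{eq:nonBranching}, the map $(\pi,d_o)$ is injective on $X'$. It embeds $\widehat A$ into $\pi(A)\times\Rbb$, so it suffices to show that $\pi(A)$ is finite-dimensional. For $A\subset S(o,R)$ this is clear, because $\pi$ is injective on $A$.

Let $A=[a,b]$. Suppose that distinct points $x,y\in A$ satisfy $\pi(x)=\pi(y)$ and $d_o(x)\le d_o(y)$. Then $x\in[o,y]$ by~\eqref{eq:nonBranching}. Say that $x\in[a,y]$; the other case is symmetric. The geodesics $[y,a]$ and $[y,o]$ both contain $x$, so one of them contains the other. As $o\notin A$, we get $a\in[y,o]$, and $\pi$ is constant on $[a,y]$.

Consequently, $\pi$ is injective on what remains of $[a,b]$ after removing the maximal initial and terminal segments on which it is constant. Hence $\pi(A)$ is a countable union of arcs and points, and $\dim\pi(A)\le1$.
\end{proof}

\begin{proposition}\label{prop:disks}
The space $X$ has property (b).
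\end{proposition}
\begin{proof}
Let $f,g:I^2\to X$. After composing with a map $\rho$ from Proposition~\ref{prop:approximation}~(i), we may assume that both images are finite-dimensional. Choose $o$ outside of them, and choose $r>0$ such that $d_o>3r$ on both images. Let $0<\varepsilon<r$. Triangulate $I^2$ so that the images of each triangle under $f$ and $g$ have diameter less than $\varepsilon$, and let $K$ be the $1$-skeleton.

\emph{Step 1: separating the skeleta.} Approximate $f|_K$ by a piecewise geodesic map. The shadow of its image is finite-dimensional by Lemma~\ref{lem:shadow}. By Lemma~\ref{lem:negligible}, we can approximate $g|_K$ by a map that misses this shadow. Since $X$ is an absolute retract, these small changes on $K$ extend to small changes on $I^2$. We may therefore assume, with the preceding strict inequalities still in force, that
\begin{equation}\label{eq:skeleta}
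\pi(f(K))\cap\pi(g(K))=\emptyset .
\end{equation}

\emph{Step 2: choosing plates.} For each triangle $\Delta$, choose a level $R_\Delta$ with
\[
\min_\Delta d_o\circ f-2\varepsilon<R_\Delta<\min_\Delta d_o\circ f-\varepsilon .
\]
Choose levels $R'_\Delta$ for $g$ in the same way, such that all the levels are distinct. They all exceed $r$. Let $0<\eta<\varepsilon/3$. With the maps of Proposition~\ref{prop:approximation}~(ii), define
\[
P_\Delta(a):=\rho_{R_\Delta}\big(f(a)^{R_\Delta+3\eta}\big),\qquad a\in\Delta .
\]
The \emph{plate} $P_\Delta(\Delta)$ is a compact finite-dimensional subset of $S(o,R_\Delta)$, and $P_\Delta(a)$ is within $8\eta$ of $f(a)^{R_\Delta}$. Define the plates of $g$ likewise.

\emph{Step 3: moving the skeleta off the shadows of the plates.} By Lemmas~\ref{lem:shadow} and~\ref{lem:negligible}, there is a map $\alpha:K\to X$ within $\eta$ of $f|_K$ that misses the shadows of all plates of $g$. Similarly, there is a map $\beta:K\to X$ within $\eta$ of $g|_K$ that misses the shadows of all plates of $f$.

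\emph{Step 4: assembling the disks.} Split each triangle $\Delta$ into an outer annulus, a middle annulus and an inner triangle. Identify both annuli with $\partial\Delta\times[0,1]$ and the inner triangle with $\Delta$. Define $F$ on these three pieces as follows, where $a\in\partial\Delta$:
\begin{itemize}[label=-]
\item on the outer annulus, $F$ runs along the radial geodesics from $\alpha(a)$ to $\alpha(a)^{R_\Delta}$, forming a \emph{wall};
\item on the middle annulus, $F$ runs along the geodesics from $\alpha(a)^{R_\Delta}$ to $P_\Delta(a)$, forming a \emph{rim};
\item on the inner triangle, $F=P_\Delta$.
\end{itemize}
Since $F=\alpha$ on $K$, this defines a continuous map $F:I^2\to X$. Define $G$ in the same way from $\beta$ and the plates of $g$.

As $\eta\to0$, the rim of $F$ over $\Delta$ converges uniformly to the curve $a\mapsto f(a)^{R_\Delta}$, $a\in\partial\Delta$, and similarly for $G$. Hence the following statements hold for small $\eta$.
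\begin{enumerate}[label=(\roman*)]
\item Walls and rims of $F$ miss walls and rims of $G$. Indeed, their images under $\pi$ are close to the disjoint compact sets in~\eqref{eq:skeleta}.
\item Rims and plates of $F$ miss rims and plates of $G$. Indeed, $d_o$ is close to one of the levels $R_\Delta$ on the former, and to one of the levels $R'_\Delta$ on the latter.
\item Walls of $F$ miss plates of $G$, and walls of $G$ miss plates of $F$. Indeed, the walls have the same projections as $\alpha(K)$ and $\beta(K)$, so Step 3 applies.
\end{enumerate}
Thus $F$ and $G$ have disjoint images. Finally, $d_o(f(a))-R_\Delta<3\varepsilon$ on $\Delta$. For small $\eta$, the set $F(\Delta)$ therefore lies within $4\varepsilon$ of $f(\Delta)$, and $F$ is within $5\varepsilon$ of $f$. The same holds for $G$ and $g$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{theo:infinite})]
The space $X$ is a compact absolute retract. It has properties (a) and (b) by Corollary~\ref{cor:carriers} and Proposition~\ref{prop:disks}, so it is a Hilbert cube manifold. A compact contractible Hilbert cube manifold is homeomorphic to $I^\infty$~\cite{chapman}.
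\end{proof}

\section{Applications}\label{s:applications}

\subsection{A metric characterization of cubes}

\begin{corollary}\label{cor:cubes}
A nonempty compact metrizable space is homeomorphic to $I^n$ for some $0\le n\le\infty$ if and only if it admits a compatible SCWR metric with strictly convex balls.
\end{corollary}
\begin{proof}
Sufficiency follows from Theorems~\ref{theo:finite} and~\ref{theo:infinite}. Conversely, every $I^n$ is homeomorphic to a compact convex subset of Hilbert space.
\end{proof}

Non-branching cannot be omitted, since a tripod has unique geodesics and strictly convex balls.

\subsection{Spheres in Busemann G-spaces}

A \emph{G-space} is a geodesic metric space with compact closed balls in which geodesics can be locally prolonged, and prolongations are unique~\cite{busemann}. Every point has a neighborhood in which any two points are joined by a unique geodesic, and this geodesic can be prolonged at both ends. A G-space is \emph{straight} if every geodesic lies on an isometric copy of $\Rbb$. We exclude the one-point space.

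\begin{corollary}\label{cor:GSpaces}
Let $X$ be a G-space and $p\in X$. Assume that there is $r_0>0$ such that all closed balls of radius at most $r_0$ with center in $\cball(p,r_0)$ are convex. Then there is $n<\infty$ such that, for all small $r>0$, the pair $(\cball(p,r),S(p,r))$ is homeomorphic to the closed unit ball of $\Rbb^n$ with its boundary. Moreover, $X$ is an $n$-manifold.

If $X$ is straight and all balls are convex, the statement about the pair holds for all $p$ and $r$, and $X$ is homeomorphic to $\Rbb^n$.
\end{corollary}
\begin{proof}
For small $r$, the ball $Y:=\cball(p,r)$ is an SCWR space with convex balls. It has finite dimension $n$ by Berestovskii's theorem~\cite{berestovskii77}, which applies to every G-space with a region in which small balls are convex. So Theorem~\ref{theo:finite} applies to $Y$, and we need to show that $\partial Y=S(p,r)$.

Let $d_p(y)<r$ and choose $q\in Y^\circ\setminus\{y\}$. The geodesic $[q,y]$ can be prolonged beyond $y$ within $Y$, so $y\in Y^\circ$ by Lemma~\ref{lem:cellsAreOpen}~(ii). If $d_p(y)=r$, then $[p,y]$ cannot be prolonged within $Y$. In this case $y$ is not essential in $Y$, so $y\in\partial Y$.

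The space $X$ is a manifold because G-spaces are topologically homogeneous~\cite{thurston}. In the straight case, the argument applies to all $p$ and $r$. The rays from $p$ then identify $X$ with the open cone over $S(p,1)\cong\Sbb^{n-1}$.
\end{proof}

This determines the topology of the spaces considered in~\cite[Problems 7.5 and 7.6]{fujiokaGu26}. It also strengthens the homogeneity of their small spheres~\cite{bhr} to a homeomorphism with the standard sphere.

\subsection{Non-branching spaces with an upper curvature bound}

The last application requires neither prolongation of geodesics nor a bound on the dimension.

\begin{corollary}\label{cor:curvature}
Let $X$ be a connected, locally compact length space in which geodesics do not branch. Assume that $X$ is locally $\mathrm{CAT}(\kappa)$, or locally nonpositively curved in the sense of Busemann. Then $X$ is either a finite-dimensional topological manifold with possibly empty boundary, or a Hilbert cube manifold.
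\end{corollary}
\begin{proof}
Small closed balls of $X$ are SCWR spaces, and we claim that they have strictly convex balls. In the $\mathrm{CAT}(\kappa)$ case this follows by comparison with the model surface~\cite{bridsonHaefliger}.

In the Busemann case, $d_p$ is convex along geodesics. If strictness fails, then $d_p$ is equal to a constant $R>0$ on a nondegenerate geodesic $[x,y]$. Let $m$ be its midpoint and let $m':=h_{p,1/2}(x)$. The Busemann inequality gives $d(m',m)\le R/2$. Hence $m'=h_{p,1/2}(m)$, contradicting non-branching.

By Corollary~\ref{cor:cubes}, every point has an open neighborhood homeomorphic to an open subset of some $I^n$ with $0\le n\le\infty$. The number $n$ is locally constant, hence constant.
\end{proof}

For example, Theorem~\ref{theo:infinite} shows that every infinite-dimensional compact convex subset of a non-branching $\mathrm{CAT}(0)$ space is a Hilbert cube. No chart in which geodesics become straight lines is needed.

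\section{Conclusion}

We have shown that convexity of balls is enough to answer Bing's question in every finite dimension, and that strict convexity is enough in infinite dimension. Non-branching provides contractions through embeddings, and with them a cone structure with a homogeneous base. Convexity of balls provides Pareto sets, which supply a chart on that base and finite-dimensional approximations of the identity.

Two questions are not settled here. The first is Problem~\ref{problem:bing} without any assumption on balls. The proof of Theorem~\ref{theo:finite} reduces it to finding a single chart as in Lemma~\ref{lem:sphereChart}. The second is whether Theorem~\ref{theo:infinite} remains true for balls that are convex but not strictly convex.

\end{document}
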